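\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\af}{\mathrm{af}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}
\title{The $K$-theoretic Peterson isomorphism in all genera}
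\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We identify the equivariant $K$-theoretic Gromov--Witten classes of a flag variety $G/P$, in every genus, with intersections of affine Schubert varieties and Harder--Narasimhan strata. For three-pointed rational curves this recovers the $K$-theoretic Peterson isomorphism. We also prove that quantum $K$-theory of $G/P$ is finite in every genus, and we give a closed formula for all of its classes in terms of the $K$-homology of the affine Grassmannian.
\end{abstract}
\maketitle

\section{The $K$-Peterson theorem in all genera}

This article extends the comparison between quantum $K$-theory of flag varieties and $K$-homology of affine Grassmannians from three-pointed rational curves to pointed curves of any genus.

Let $G$ be a simple, simply connected complex group, with opposite Borel subgroups $B,B^-$, torus $T=B\cap B^-$, Weyl group $W$, simple roots $\alpha_i$ $(i\in I)$ and coroot lattice $\Lambda^\vee$. Let $P\supset B$ be the parabolic subgroup given by $I_P\subset I$, and put $X=G/P$. Then $H_2(X)$ is the quotient of $\Lambda^\vee$ by the $\alpha_i^\vee$ with $i\in I_P$. We write $Q^d$ for the Novikov monomial of $d\in H_2(X)$, and $Q_i=Q^{\alpha_i^\vee}$ for $i\notin I_P$. Let $\hat d\in\Lambda^\vee\otimes\mathbb Q$ be the lift of $d$ on which the roots in $I_P$ vanish.

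For $w\in W$, let $\cO^w\in K_T(X)$ be the class of $Y(w)=\overline{B^-wP/P}$. Let $W_\af^-$ be the set of minimal representatives of $W_\af/W$, and let $\cO_x\in K_0^T(\Gr)$ be the class of the affine Schubert variety $X_x$, for $x\in W_\af^-$. Lam, Li, Mihalcea and Shimozono \cite{LLMS} conjectured, for $P=B$, that the $R(T)$-linear map
\[
\Psi(\cO_{wt_\lambda})=Q^\lambda\cO^w
\]
carries the Pontryagin product to the small quantum $K$-product. They also proved a closed formula for the Pontryagin structure constants. Kato proved the conjecture \cite{Ka1} and extended it to all $P$ \cite{Ka2}.

On the quantum side we consider, for $2g-2+n>0$, the classes
\[
\Omega_{g,d}(a_1,\dots,a_n)=\mathrm{st}_*\Big(\cO^{\rm vir}\cdot\prod_j\ev_j^*a_j\Big)\in R(T)\otimes K(\Mb_{g,n}),
\qquad \Omega_g=\sum_dQ^d\,\Omega_{g,d}.
\]
Here $\mathrm{st}:\Mb_{g,n}(X,d)\to\Mb_{g,n}$ is stabilization and $\cO^{\rm vir}$ is the virtual structure sheaf \cite{Lee}. We use the $K$-theory of the stack $\Mb_{g,n}$, so the Euler characteristics of these classes are the $K$-theoretic Gromov--Witten invariants.

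On the affine side, let $n\geq1$ and $x_1,\dots,x_n\in W_\af^-$. Placing $X_{x_j}$ at the $j$th marked point gives a bundle $p:\mathbf X\to\Mb_{g,n}$ with fibre $\prod_jX_{x_j}$. Modifying the trivial $G$-bundle at the marked points gives a map $h:[\mathbf X/T]\to\fB$, where $\fB$ is the smooth stack of stable pointed curves with a $G$-bundle.

Call $\nu\in H_2(X)$ \emph{deep} if $\ip{\alpha_i}{\hat\nu}<-c_P$ for all $i\notin I_P$. The constant $c_P\geq 0$ depends only on $P$ and $g$ and is chosen in Section~\ref{s:hecke}; we have $c_B=0$. For deep $\nu$, the closure in $\fB$ of the locus of bundles on smooth curves having a $P$-reduction of degree $\nu$ is the closure of a Harder--Narasimhan stratum. Let $\cO^\nu$ be the derived direct image of the structure sheaf of a resolution of this closure, and set
\[
c^{\,\nu}_{g;\,x_1,\dots,x_n}=p_*h^*\cO^\nu\in R(T)\otimes K(\Mb_{g,n}).
\]
For $(g,n)=(0,3)$, localization shows that this is the pairing of $\cO^\nu$ with the Pontryagin product $\cO_{x_1}\cO_{x_2}\cO_{x_3}$.

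\begin{thm}\label{T:main}
Let $x_j=u_jt_{\lambda_j}\in W_\af^-$ and $d\in H_2(X)$. Assume that $\nu=d+\lambda_1+\dots+\lambda_n$ is deep. Then, in every genus,
\[
c^{\,\nu}_{g;\,x_1,\dots,x_n}=\Omega_{g,d}(\cO^{u_1},\dots,\cO^{u_n}).
\]
\end{thm}

Every choice of $d,u_1,\dots,u_n$ occurs, since the $\lambda_j$ can be taken arbitrarily antidominant.

The conjecture of \cite{LLMS} implies that the small quantum $K$-product is finite, a fact also proved in \cite{ACT}. This property persists in higher genus, although the moduli spaces are then obstructed.

\begin{thm}\label{T:finite}
For every $X=G/P$, every genus $g$ and every $n\geq1$ with $2g-2+n>0$, the series
\[
\prod_{i\notin I_P}(1-Q_i)\cdot\Omega_g(\cO^{u_1},\dots,\cO^{u_n})
\]
is a polynomial in $Q$. For $P=B$, its coefficient of $Q^d$ vanishes unless
\[
\ip{\alpha_i}{d}\leq 2g+\#\{j\mid u_js_i<u_j\}\qquad\text{for all } i\in I.
\]
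\end{thm}

Our third result extends the closed formula of \cite{LLMS}. Proposition~\ref{P:graph} writes $\Omega_g$ as a sum over stable graphs, with all weights determined by one operator $S$. Theorem~\ref{T:formula} computes $S$ from the affine localization coefficients of \cite{LLMS}, with loop rotation retained. This formula holds after tensoring with $F=\operatorname{Frac}R(T)$. It reduces the numerical invariants to Euler characteristics of tautological classes on $\Mb_{g,n}$, which we do not evaluate in general. Section~\ref{s:example} works out an example.

\begin{remark}
The comparison theorems \cite{Ka1,Ka2}, like the recent positivity theorem \cite{BCMP}, concern genus zero. Peterson's cohomological theorem is proved in \cite{LS}. The closest work to ours is Chow and Leung's second proof \cite{CL} of Kato's theorem. We borrow from it the use of sections of bundles parametrized by Bott--Samelson varieties.
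\end{remark}

\begin{remark}
Proposition~\ref{P:hecke} is a coherent counterpart of the Hecke property of geometric Eisenstein series \cite{BG}. For a fixed smooth curve, the compactification that it uses is Campbell's \cite{Ca}. Koll\'ar's theorem was brought into quantum $K$-theory in \cite{BM}. Lemma~\ref{L:rc} is a variant of the results on Abel maps in \cite{dJHS,Zhu}.
\end{remark}

\begin{remark}
The graph sum is modelled on Givental's cohomological formula \cite{Gi1}, and it uses the formalism of his series \cite{Gi2}. The genus zero content of Lemma~\ref{L:points} is in Parts III and VII of that series, and its cohomological analogue is the $\kappa$-class formula of \cite{KMZ}. Braverman and Finkelberg \cite{BF} obtained the $J$-function of $G/B$ as a limit of characters of slices in $\Gr$; Theorem~\ref{T:formula} is a limit of a similar kind.
\end{remark}

\section{Quantum $K$-theory of flag varieties}

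\subsection{Conventions}
A \emph{contraction} is a map $\tilde C\to C$ of pointed prestable curves that only collapses trees of rational curves. A deformation of $\tilde C$ induces a unique deformation of the contraction. Hence the stack of contractions is \'etale over the stack $\fM_{g,n}$ of prestable curves, and is smooth.

For an open substack $M\subset\fM_{g,n}$, let $M(X,d)$ parametrize a curve $C\in M$ and a stable map $\tilde C\to C\times X$ of degree $d$ whose first component is a contraction. Pushing forward to $M$ defines a series $\Omega_M$ as above. We use three choices of $M$.
\begin{itemize}
\item $M=\Mb_{g,n}$, for which $M(X,d)=\Mb_{g,n}(X,d)$.
\item $M_1=B\Gm\subset\fM_{0,2}$, given by $(\PP^1,0,\infty)$. The coordinate $z$ has character $q$.
\item $M_2=[\A^1/\Gm^2]\subset\fM_{0,2}$, which also contains the chain of two lines with one marking on each. The cotangent lines at its node have characters $q_1,q_2$, and those at the markings have characters $q_1^{-1},q_2^{-1}$.
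\end{itemize}

The Adams operation $\psi^k$ acts on $K$-classes and raises $e^\beta$, $q$ and $Q^d$ to the $k$th power. Put $\Exp(a)=\exp\sum_{k\geq1}\psi^k(a)/k=\sum_m\operatorname{Sym}^ma$. A rational function of the $q$ variables is \emph{regular} if its denominator is a product of factors $1-\mathbf q\,e^\beta$, where $\mathbf q$ is a monomial and $\beta\neq0$. Line bundles on smooth proper Deligne--Mumford stacks are quasi-unipotent in rational $K$-theory, so regular functions can be evaluated on them.

When a finite group permutes the factors of a tensor product, the product has its natural equivariant structure, with Koszul signs. On the inertia stack, a cycle of $k$ factors under a symmetry $\tau$ contributes the trace of $\tau^k$ on one factor, with $\psi^k$ applied to its coefficients. This rule determines the class rationally. It also makes sense for regular functions of line bundles with coefficients in $F[[Q]]$. A function of two line bundles that may be interchanged carries one further datum, its \emph{flip trace}. This is the trace of a symmetry that interchanges the two lines, as a function of the scalar $r$ by which that symmetry acts on their tensor product.

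We call a variety rationally connected if it is irreducible and its smooth projective models are rationally connected.

\begin{lemma}\label{L:bir}
All stacks in this lemma are of finite type over $\C$, and all morphisms are of Deligne--Mumford type.
\begin{enumerate}
\item[(a)] Let $\rho:\mathfrak G\to\fK$ be a proper dominant morphism of smooth irreducible stacks, with rationally connected general fibre. Then $R\rho_*\cO=\cO$.
\item[(b)] Let $\fK,\fK'$ be smooth, irreducible, and proper over a stack $\mathfrak Y$. Suppose that an integral locally closed substack $U\subset\fK\times_{\mathfrak Y}\fK'$ dominates both factors with rationally connected general fibres. Then $\cO_\fK$ and $\cO_{\fK'}$ have isomorphic derived direct images on $\mathfrak Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is smooth-local on $\fK$, which we may thus take to be a variety. The coarse space of $\mathfrak G$ then has rational singularities, so we may replace it by a smooth birational model that is projective over $\fK$. The general fibre has $H^*(\cO)=\C$. After compactifying, the claim is \cite[Theorem 7.1]{Ko}. For (b), take a functorial resolution of the closure of $U$ and apply (a) to both projections.
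\end{proof}

\subsection{Forgetting points}
Let $\pi:\mathcal C\to M$ be the universal curve and put $\omega=\omega_\pi(p_1+\dots+p_n)$. Let $\pi_m:M[m]\to M$ parametrize contractions $\tilde C\to C$ with $m$ new marked points, stable as maps to $C$. On $M[m]$, write $\tilde L_i$ and $L'_j$ for the cotangent lines at the old and new points. Write $L_i$ for the cotangent lines on $M$.

An \emph{input} is a power series in $Q$ and an auxiliary grading variable $s$, with coefficients in $R(T)[q^{\pm1}]$.

\begin{lemma}\label{L:points}
Let $V$ be an input with no terms of degree zero in $Q$. There are an input $f$ and a linear operator $A\mapsto\bar A$ on inputs, depending only on $V$, such that for all $M$
\begin{equation}\label{E:points}
\sum_{m\geq0}\pi_{m*}\Big(\prod_{i=1}^nA_i(\tilde L_i)\prod_{j=1}^mV(L'_j)\Big)^{S_m}
=\prod_{i=1}^n\bar A_i(L_i)\cdot\Exp\big(R\pi_*f(\omega)\big).
\end{equation}
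The identity is compatible with permutations of markings and of connected components. It also holds $\Gm$-equivariantly for the curve $\A^1$, with or without a marking at $0$.
\end{lemma}

\begin{proof}
Let $\omega_j$ be the pullback of $\omega$ along the $j$th map $M[m]\to\mathcal C$. We allow the more general inputs $V(L'_j,\omega_j)$ and $A_i(\tilde L_i,L_i)$.

Suppose first that these do not involve their first variables. The map $M[m]\to\mathcal C^m$ is a resolution of the fibre power, whose singularities are toric and hence rational. So \eqref{E:points} follows from the K\"unneth formula.

In general, let $K$ range over sets of at least two marked points, at most one of them old. Let $D_K$ be the divisor on which these points form a rational tail contracted in $C$. Then
\[
\tilde L_i=L_i\Big(\sum_{K\ni i}D_K\Big),\qquad
L'_j=\omega_j\Big(\sum_{K\ni j,\ K\text{ has no old point}}D_K\Big).
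\]
For monomial inputs, the integrand is therefore a product of powers of the $L_i$ and $\omega_j$, times $\bigotimes_K\cO(k_KD_K)$. Here $k_K$ is the exponent of $\tilde L_i$ if $K$ contains the old point $i$. Otherwise it is the sum of the exponents of the $L'_j$ with $j\in K$. Expand each factor by the canonical identity
\[
\cO(kD)=1+\cO_D\cdot\frac{N^k-1}{1-N^{-1}},\qquad N=\cO(D)|_D.
\]

The $D_K$ cross normally, and they meet only when the sets are nested or disjoint. Group the terms according to their maximal sets $K_1,\dots,K_l$. The intersection of the corresponding divisors is $M[m']\times\prod_a\Mb_{0,|K_a|+1}$, where each $K_a$ has become one marked point of $M[m']$. The conormal bundle of $D_{K_a}$ is the product of the two cotangent lines at its node. The classes coming from proper subsets of $K_a$ are pulled back from $\Mb_{0,|K_a|+1}$. For $j\in K_a$, the bundle $\omega_j$ restricts to the copy of $\omega$ at that node, and this is trivial if $K_a$ contains an old point.

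Push forward along the factors $\Mb_{0,|K_a|+1}$ and take invariants. We obtain the left side of \eqref{E:points} again, with new inputs
\[
V(\omega,\omega)+V^\sharp(L',\omega),\qquad A(L,L)+A^\sharp(\tilde L,L).
\]
The corrections are Euler characteristics on the spaces $\Mb_{0,|K|+1}$. They do not depend on $M$, and $A^\sharp$ is linear in $A$. A term of a correction has $k_K\neq0$. It therefore uses one input monomial that involves its first variable, and at least one further factor $V$. So each repetition of the procedure raises the order in $Q$ of the terms involving the first variables, and the limit is the case already treated.

Every step is canonical and takes place over $\mathcal C^m$. This gives the last two assertions.
\end{proof}

\subsection{A sum over stable graphs}
Using $\Mb_{0,2}(X,d)$, define
\[
S(a)=a+\sum_{d>0}Q^d\,\ev_{1*}\frac{\ev_2^*a}{1-qL_1},\qquad J=S(1).
\]
By the string equation \cite{Lee}, we also have $J=1+\sum_{d>0}Q^d\ev_*\frac1{(1-q)(1-qL)}$ on $\Mb_{0,1}(X,d)$. For $v\in X^T$, write $T_v$ for the tangent space, and define $f_v$ and $R_v$ by
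\begin{equation}\label{E:fR}
J|_v=\Exp\frac{f_v(q)}{1-q},\qquad S(a)|_v=R_v(a;q)\,\Exp\frac{f_v(1)}{1-q}.
\end{equation}
Put $\eta_v^\pm=\Exp(f_v)|_{q=\pm1}/\lambda_{-1}(T_v^*)$. These evaluations are justified by the next proposition. Let $\E$ denote the Hodge bundle.

\begin{prop}\label{P:graph}
The coefficients of $f_v$ and $R_v(a;q)$ are regular. In $(F\otimes K(\Mb_{g,n}))[[Q]]$,
\begin{multline}\label{E:graph}
\Omega_g(a_1,\dots,a_n)=\sum_\Gamma\mathrm{gl}_{\Gamma*}\sum_{v}\ \prod_{\rm vertices}
\frac{\lambda_{-1}(\E\otimes T_v^*)}{\lambda_{-1}(T_v^*)}\Exp\big(R\pi_*f_v(\omega)\big)\\
\times\prod_{\rm legs}R_v(a_j;L_j)\prod_{\rm edges}\Delta_{vv'}(L,L').
\end{multline}
Here $\Gamma$ runs over stable graphs, $\mathrm{gl}_\Gamma:[\Mb_\Gamma/\operatorname{Aut}\Gamma]\to\Mb_{g,n}$ is the gluing map, the inner sum is over labellings of the vertices by $X^T$, and $L,L'$ are the cotangent lines at an edge.

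The edge term $\Delta_{vv'}$ and the flip trace $\Delta'_v(r)$ of $\Delta_{vv}$ are the unique series with regular coefficients for which, for all $a,b\in K_T(X)$, the sums
\begin{gather}
\sum_{v,v'}\Big(\delta_{vv'}\eta_v^++(1-q_1q_2)\,\eta_v^+\eta_{v'}^+\Delta_{vv'}(q_1,q_2)\Big)R_v(a;q_1^{-1})R_{v'}(b;q_2^{-1}),\label{E:edge}\\
\sum_v\Big(\eta_v^-+(1-q^2)\,\psi^2(\eta_v^+)\,\Delta'_v(q^2)\Big)\,\psi^2\big(R_v(a;q^{-1})\big)\label{E:flip}
\end{gather}
are independent of $q_1,q_2$ and $q$.
\end{prop}

\begin{proof}
\emph{Fixed loci.} We apply virtual localization \cite{Qu} for $T$ on $M(X,d)$, for all three choices of $M$. For $M_1$ and $M_2$ we work equivariantly on the atlas.

A fixed map sends each component of $C$ to a point of $X^T$. Let $C_0\subset\tilde C$ be the union of those connected components of the preimage of $X^T$ that contain a component of $C$. The rest of $\tilde C$ consists of trees. They meet $C_0$ at \emph{roots}, which lie on components not contracted in $X$. There are three kinds of trees: tails (one root, no marking), legs (one root, one marking), and bridges (two roots, no marking).

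Cutting $C$ at the nodes beneath the bridges gives a graph $\Gamma$, labelled by $X^T$. The curve $C_0$ is the cut curve with new points added as in Lemma~\ref{L:points}, one for each tail. Conversely, all such data can be glued. Since $T_v$ has no zero weight, the fixed loci are unobstructed.

The trees of each kind form a union of fixed components of $\Mb_{0,1}(X,d)$ or $\Mb_{0,2}(X,d)$. Let $N$ be the normal bundle of this union, minus $T_v$ for each root mapping to $v$. Let $L$, or $L_1$ and $L_2$, be the cotangent lines at the roots; they have nonzero $T$-weights. Set
\begin{align*}
V_v(q)&=\sum_dQ^d\chi\Big(\text{tails},\frac1{\lambda_{-1}(N^*+qL)}\Big),\\
A_v(a;q)&=a|_v+\sum_dQ^d\chi\Big(\text{legs},\frac{\ev^*a}{\lambda_{-1}(N^*+qL)}\Big),\\
A_{vv'}(q_1,q_2)&=\sum_dQ^d\chi\Big(\text{bridges},\frac1{\lambda_{-1}(N^*+q_1L_1+q_2L_2)}\Big).
\end{align*}
The virtual normal bundle of a fixed locus consists of $R\pi_*\cO\otimes T_v$ at each vertex, the bundles $N$, and the smoothings of the roots. The first of these gives the Hodge factor in \eqref{E:graph}. The others give the left side of \eqref{E:points}, with $V_v$ at the new points, $A_v(a_j;q)$ at the markings, and $A_{vv'}$ at the two ends of each edge.

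Replace $\lambda_{-1}$ by $\lambda_{-s}$ in the three displayed series, so that they become inputs. Lemma~\ref{L:points} then gives a formula of the shape \eqref{E:graph}, with weights depending on $s$. The edge term is obtained by applying $A\mapsto\bar A$ in both variables of $A_{vv'}$.

\emph{Vertices and legs.} Apply \eqref{E:points} to $\A^1$, first unmarked and then marked at $0$. The right sides are
\[
\Exp\frac{f(q)}{1-q}\qquad\text{and}\qquad\bar A(q)\Exp\frac{f(1)}{1-q}.
\]
Apart from the unstable terms, the $\Gm$-fixed loci on the left are $\Mb_{0,m+1}$ and $\Mb_{0,m+2}$, with conormal bundles $q\oplus qL_0$ and $qL_0$. Hence the coefficients of $Q^d$ on the left are rational functions. Their denominators are products of factors $1-q^k$ and $1-s^jq^ke^\beta$, with $j>0$ and $\beta\neq0$.

The same is then true of $f$. But the expansion of $f$ in $s$ has Laurent polynomial coefficients, so the factors $1-q^k$ cancel. This argument applies next to $\bar A$, and to each variable of the edge term. It applies to the flip trace as well, since that is transformed by the operator $A\mapsto\bar A$ with $\psi^2$ applied to its coefficients. So we may put $s=1$, and all weights become regular.

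At $s=1$ the two left sides are the $T$-localization formulas for $J|_v$ and $S(a)|_v$. Therefore the vertex and leg weights are those of \eqref{E:fR}.

\emph{Edges.} For $d>0$, the map $M_2(X,d)\to M_2\times\Mb_{0,2}(X,d)$ is a proper map of smooth stacks whose general fibre is a compactification of $\Gm$. By Lemma~\ref{L:bir}(a), the class $\Omega_{M_2}(a,b)$ is pulled back from a point. This is also true in degree zero, and for $a=b$ it holds equivariantly for the exchange of the markings.

Two graphs contribute on $M_2$. The one with an edge has $\mathrm{gl}_*1=1-q_1q_2$. On a two-pointed chain $\omega$ is trivialized by $dz/z$, and exchanging the ends acts on this form by $-1$. Thus \eqref{E:edge} is the graph sum for $\Omega_{M_2}(a,b)$, and \eqref{E:flip} is the flip trace of $\Omega_{M_2}(a,a)$ at $r=q^2$. So both are constant.

The constants are found by putting the variables equal to $1$, where the edge terms drop out. The matrix $(R_v(\cO^w;q))$ is invertible, because at $Q=0$ it is the triangular matrix $(\cO^w|_v)$. Hence $\Delta$ and $\Delta'$ are determined.
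\end{proof}

\section{$K$-homology of the affine Grassmannian}

Let $\Gr=G((z))/G[[z]]$, and let $\cI\subset G[[z]]$ be the preimage of $B^-$. If $x=wt_\lambda\in W_\af^-$, then $\lambda$ is antidominant and $w$ is minimal modulo the stabilizer of $\lambda$. The variety $X_x$ is the closure of the cell $X_x^\circ=\cI z^{w\lambda}$. Finite and affine Schubert varieties have rational singularities \cite[Chapter 8]{Ku}. We fix Bott--Samelson resolutions $\tilde X_x$ and $\tilde Y(w)$. The first is equivariant for $\cI$ and for changes of the coordinate $z$, and the second for $B^-$.

\subsection{Stable reductions of bundles}
Let $M$ be $\Mb_{g,n}$ or $M_1$, and let $\fB$ be the stack of curves $C\in M$ with a $G$-bundle $\cP$. For $\beta\in H_2(X)$, let $\fK_\beta$ parametrize such a pair, together with a contraction $\tilde C\to C$ and a stable map $\sigma:\tilde C\to\cP/P$ over $C$ of degree $\beta$. The degree is the topological type of the resulting $P$-bundle, normalized to be the usual degree when $\cP$ is trivial.

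A $G$-bundle on $\tilde C$ descends to $C$ exactly when it is trivial on the contracted trees, and this is an open condition. Hence $\fK_\beta$ is open in the stack of contractions equipped with a $P$-bundle on $\tilde C$. It is therefore smooth, of dimension
\[
\dim M+(g-1)\dim P+c_1(\beta),\qquad c_1(\beta)=\ip{c_1(X)}{\beta}.
\]
The locus $\fK_\beta^\circ$ where $\tilde C$ is smooth is dense. It is irreducible, because bundles of one topological type on a smooth curve form a connected stack \cite{Ho}.

The map $\fK_\beta\to\fB$ is proper. Indeed, stable maps have unique limits, and the limiting map to $C$ is again a contraction. This is automatic for $M_1$, and for $\Mb_{g,n}$ it follows from the uniqueness of stable models. Let $Z_\beta$ be the derived direct image of $\cO_{\fK_\beta}$ on $\fB$. Complexes will be compared on a quasi-compact open substack containing all the bundles in question.

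For a fixed contraction, the relative tangent complex of $\fK_\beta\to\fB$ is $R\Gamma(\sigma^*T_{(\cP/P)/C})$. So the derived restriction of $\cO_{\fK_\beta}$ to a family of bundles is the virtual structure sheaf of its space of stable sections; see \cite{Qu}. For the trivial bundle this space is $M(X,\beta)$.

Let $\fB^{\rm par}\to\fB$ add a $B^-$-reduction of $\cP$ at every marked point. At each marked point $p_j$ we impose one of two conditions.
\begin{itemize}
\item A \emph{Schubert condition} $w$ is a lift of $\sigma(p_j)$ to the twisted form of $\tilde Y(w)$.
\item A \emph{Hecke condition} $x$ is a point of the twisted form of $\tilde X_x$. In this case $\sigma$ is a stable reduction of the bundle obtained by modifying $\cP$ at $p_j$ accordingly.
\end{itemize}
The resulting stack is proper over $\fB^{\rm par}$. It is also a fibre bundle over $\fK_\beta$. A marked point contributes the fibre $B^-\backslash(G\times_X\tilde Y(w))$ or $\cI\backslash(G((z))\times_\Gr\tilde X_x)$. These are smooth and irreducible, of dimensions $\dim G/B-\operatorname{codim}Y(w)$ and $\dim G/B+\ell(x)$. So the stack is smooth and irreducible.

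\subsection{Hecke modifications}\label{s:hecke}

\begin{prop}\label{P:hecke}
Let $x=wt_\lambda\in W_\af^-$. Replace a Schubert condition $w$ by the Hecke condition $x$, and the degree $\beta$ by $\beta+\lambda$. Then the derived direct image of the structure sheaf on $\fB^{\rm par}$ does not change.
\end{prop}

\begin{proof}
Let $\fK'$ and $\fK$ be the stacks before and after the replacement, made at the point $p$. Let $U'\subset\fK'$ be the open substack where $\tilde C$ is smooth and $\sigma(p)$ lies in the open cell of $Y(w)$. The group $\cI$ acts transitively on arcs in $X$ centred in this cell. So over $U'$ we may trivialize $\cP$ on the disc at $p$, compatibly with the $B^-$-reduction, so that $\sigma$ is the constant $wP$.

Put $\mu=w\lambda$. The cell $X_x^\circ$ is the product of the root subgroups of
\begin{equation}\label{E:cell}
z^k\mathfrak g_\alpha,\qquad \epsilon(\alpha)\leq k<\ip\alpha\mu,
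\end{equation}
where $\epsilon(\alpha)$ is $1$ for $\alpha>0$ and $0$ for $\alpha<0$.

Let $L$ be the Levi subgroup of $P$, and let $U_P^\pm$ be the unipotent radicals of $P$ and its opposite. Let $\Gr_L^\lambda$ be the component of $\Gr_L$ containing $z^\lambda$. By the Iwasawa decomposition, a modification $\gamma$ changes the degree of $\sigma$ by $\lambda$ exactly when $\gamma\in wU_P^+((z))\Gr_L^\lambda$. Since $\lambda$ is antidominant, \eqref{E:cell} shows that $X_x^\circ\subset wU_P^-((z))\Gr_L^\lambda$.

Consider a general dominant cocharacter of the centre of $L$, conjugated by $w$. A point lying in both sets has its two limits in one connected fixed component, so it is fixed. The relevant $\gamma\in X_x^\circ$ therefore form the affine space $X_x^\circ\cap w\Gr_L$. These spaces give an affine space bundle $U\to U'$. Extending $\sigma$ over $p$ gives a monomorphism $U\to\fK$.

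The roots in \eqref{E:cell} that are not roots of $wLw^{-1}$ are weights $\chi$ of $T_{wP}$. By the minimality of $w$, every such weight has $\ip\chi\mu\geq\epsilon(\chi)$. Hence
\begin{align*}
\dim U-\dim\fK'&=\ell(x)-\sum_\chi\big(\ip\chi\mu-\epsilon(\chi)\big)\\
&=\ell(x)+c_1(\lambda)+\operatorname{codim}Y(w)=\dim\fK-\dim\fK'.
\end{align*}
A monomorphism of smooth irreducible stacks of equal dimension is an open immersion. Now Lemma~\ref{L:bir}(b) applies to $U\subset\fK\times_{\fB^{\rm par}}\fK'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Apply Proposition~\ref{P:hecke} at every marked point. Then restrict, $T$-equivariantly, to the trivial bundle with its standard $B^-$-reductions. Since Schubert varieties have rational singularities, we obtain for every $d$
\begin{equation}\label{E:hecke}
\Omega_{g,d}(\cO^{u_1},\dots,\cO^{u_n})=p_*h^*Z_{d+\lambda_1+\dots+\lambda_n}.
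\end{equation}

It remains to show that $Z_\nu\cong\cO^\nu$ for deep $\nu$. Bundles for the adjoint group of $L$ have finitely many topological types. So the Harder--Narasimhan type of a general $L$-bundle of degree $\nu$ differs from $\hat\nu$ by an element of a fixed finite set. Choose $c_P$ to bound the absolute values of the $\alpha_i$ on this set. For $P=B$ the set is $\{0\}$.

Take a general $P$-bundle of deep degree $\nu$. The canonical reduction of its Levi bundle then induces the canonical reduction of the associated $G$-bundle. The latter is unique \cite{Be}, so it determines the $P$-reduction. Moreover $H^0(\mathfrak g/\mathfrak p)=0$, since all slopes of this bundle are negative. Thus $\fK_\nu\to\fB$ is a monomorphism on a dense open substack. It is therefore birational onto its image, which is the closure of the stratum. Lemma~\ref{L:bir}(b) gives $Z_\nu\cong\cO^\nu$.
\end{proof}

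\subsection{Finiteness}
Write $\varpi_j$ for the fundamental weights.

\begin{lemma}\label{L:rc}
Let $C$ be a smooth curve of genus $g$ and let $P'\supset B$ be parabolic. Suppose that $\beta\in\Lambda^\vee$ satisfies $\ip{\alpha_j}\beta\geq4g+2$ for all $j\in I_{P'}$. Send a $B$-bundle to its $P'$-bundle and to its line bundles of weights $\varpi_j$, $j\in I_{P'}$. The resulting map
\[
\Bun_B^\beta(C)\to\Bun_{P'}(C)\times\Pic(C)^{I_{P'}}
\]
dominates a connected component, with rationally connected general fibre.
\end{lemma}

\begin{proof}
The fibres depend only on the induced bundle for the Levi subgroup $L'$ of $P'$. So we work with $L'$ and its Borel subgroup. For a Borel reduction $\sigma$, the bundle $\mathfrak l'/\mathfrak b$ is filtered by height. Its graded pieces are sums of line bundles $N_\alpha$ of degree $\ip\alpha\beta$, indexed by the positive roots of $L'$. These have no $H^1$. Hence the map to $\Bun_{L'}$ is smooth, and the tangent space to its fibre $\Sigma$ at $\sigma$ has graded pieces $H^0(N_\alpha)$.

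Write $N_j=N_{\alpha_j}$. The reduction determines an extension of $N_j$ by $\cO$, with connecting map $\delta_j:H^0(N_j)\to H^1(\cO)$. Put $V_j=\ker\delta_j$. We claim that for general $\sigma$ the maps $\delta_j$ are onto, and that
\begin{equation}\label{E:mult}
V_j\cdot H^0(N_\alpha)=H^0(N_j\otimes N_\alpha),\qquad V_j\cdot V_k=H^0(N_j\otimes N_k)\quad(j\neq k).
\end{equation}

These conditions are open, and the extension classes in $H^0(K_C\otimes N_j)^*$ can be prescribed freely. Choose disjoint general divisors $D_j$ of degree $g+1$. Let the $j$th class be a general combination of evaluations at the points of $D_j$. Then $\delta_j$ is onto, $V_j$ contains $H^0(N_j(-D_j))$, and $V_j$ has no base point on $D_j$.

Multiplication of sections is surjective for two line bundles of degree at least $2g+1$ \cite{Mu}. So if $\deg N\geq3g+1$, the space $V_j\cdot H^0(N)$ contains $H^0(N_j\otimes N(-D_j))$. It also surjects onto the restriction to $D_j$, and hence equals $H^0(N_j\otimes N)$. This gives the first equality in \eqref{E:mult}. It also shows that $V_j\cdot V_k$ contains all sections vanishing on $D_j$ and all sections vanishing on $D_k$. These span, which proves the claim.

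On $H^0(N_j)$, the differential of the Abel map $\Sigma\to\Pic(C)^{I_{P'}}$ is $\delta_j$ in the $j$th coordinate and zero in the others. This proves dominance.

Consider the reductions that have the same $T$-bundle as $\sigma$ and induce the same reduction to the minimal parabolic of $\alpha_j$. They form an open subset of a projective space, with tangent space $V_j$. So at a general point, every $V_j$ is tangent to the maximal rationally connected fibration of $\Sigma$. The tangent distribution of this fibration is closed under brackets. On the graded pieces, brackets are computed pointwise on $C$ from the Lie bracket of root spaces. By \eqref{E:mult} and induction on height, the graded pieces of the distribution contain $H^0(N_\alpha)$ for all nonsimple $\alpha$. Its codimension is therefore at most $g|I_{P'}|$. The Abel map is constant on rationally connected varieties, so the components of its general fibre are the fibres of this fibration.

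It remains to prove irreducibility. The tangent space just computed surjects onto $\mathfrak l'/\mathfrak b$ at a general point of $C$. So general members of any two components of a general fibre are generically opposite. It is thus enough to show that generically opposite pairs form an irreducible locus in the fibre square of our map.

The stack of $L'$-bundles with two generically opposite reductions of degree $\beta$ is the open zastava stack. It is flat over $\Bun_T^\beta\times\prod_jC^{(\theta_j)}$, where $\sum\theta_j\alpha_j^\vee=\beta-w_0\beta$ and $w_0$ is the longest element for $L'$. Its fibres over disjoint reduced divisors are tori \cite{BFGM}. The two $T$-bundles agree exactly when each divisor lies in a complete linear system determined by the first $T$-bundle. Since $\theta_j\geq4g+2$, these systems form a product of projective bundles over $\Bun_T^\beta$, and their general members are reduced and disjoint. Our locus is flat over this irreducible base with irreducible general fibre. So it is irreducible.
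\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:finite}]
Fix $i\notin I_P$ and let $I_{P'}=I_P\cup\{i\}$. A $P$-reduction on a smooth curve determines a $P'$-reduction and a line bundle of weight $\varpi_i$. Twisting this line bundle by a multiple of $p_1$ gives a map
\[
\phi_\beta:\fK^\circ_\beta\to\fK^\circ_{\beta,P'}\times_{\mathcal M_{g,n}}\Pic^0,
\]
where $\fK_{\beta,P'}$ is the corresponding stack for $P'$. The target is the same for $\beta$ and $\beta-\alpha_i^\vee$. Suppose that both maps are dominant with rationally connected general fibres. Their fibre product over a dense open substack then satisfies Lemma~\ref{L:bir}(b), so $Z_\beta\cong Z_{\beta-\alpha_i^\vee}$. The same reasoning applies over $\fB^{\rm par}$ in the presence of Schubert conditions.

If $\ip{\alpha_i}{\hat\beta}$ is large, then $\beta$ has a lift to $\Lambda^\vee$ that satisfies Lemma~\ref{L:rc} for both $P$ and $P'$. Indeed, one adds to $\hat\beta$ a bounded combination of the coroots in $I_P$. Consider the maps
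\[
\Bun_B\to\Bun_P\times\Pic^{I_P}\xrightarrow{\ \phi_\beta\times\mathrm{id}\ }\Bun_{P'}\times\Pic\times\Pic^{I_P}
\]
on the relevant components. The first is dominant, and the composite is dominant with rationally connected general fibre. So $\phi_\beta$ has the required property. By \eqref{E:hecke}, there is a constant $c_i$, independent of $d$, such that
\begin{equation}\label{E:stab}
\Omega_{g,d}(\cO^{u_1},\dots,\cO^{u_n})=\Omega_{g,d-\alpha_i^\vee}(\cO^{u_1},\dots,\cO^{u_n})
\qquad\text{if }\ip{\alpha_i}{\hat d}>c_i.
\end{equation}

For $j\notin I_P\cup\{i\}$, the lift $\widehat{\alpha_j^\vee}$ is $\alpha_j^\vee$ plus a nonnegative combination of the coroots in $I_P$. So subtracting $\alpha_j^\vee$ from $d$ does not decrease $\ip{\alpha_i}{\hat d}$. Hence the coefficient of $Q^d$ in the theorem vanishes unless $\ip{\alpha_i}{\hat d}\leq c_i$ for all $i\notin I_P$. The inverse Cartan matrix has nonnegative entries, so only finitely many effective $d$ remain.

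Now let $P=B$ and $k=\#\{j\mid u_js_i<u_j\}$. We show that \eqref{E:stab} holds with $c_i=2g+k$. This time we impose the Schubert conditions $u_j$ and restrict to open cells. The $P'$-reduction gives a rank two bundle $\mathcal V$, and the $B^-$-reductions give a line in each fibre $\mathcal V_{p_j}$. A $B$-reduction is a line subbundle $\mathcal A\subset\mathcal V$. It must pass through the $j$th line if $u_js_i<u_j$, and avoid it otherwise.

Let $\mathcal V'\subset\mathcal V$ be the subsheaf defined by the $k$ incidence conditions. The fibres of $\phi_\beta$ are open subsets of $\PP H^0(\mathcal A^{-1}\mathcal V')$, so only dominance needs proof. For this it suffices to find one point where $H^1(\mathcal A^{-1}\mathcal V')=0$, since the section then extends to all nearby pairs $(\mathcal V',\mathcal A)$.

The bundle $\mathcal A^{-1}\mathcal V'$ is an extension by $\cO$ of a line bundle $N$ of degree $\ip{\alpha_i}\beta-k$, and its class may be prescribed freely. If $\deg N\geq2g-1$, then $H^1(N)=0$ and $h^0(N)\geq g$. Take the class to be a sum of evaluations at $g$ general points. Then $H^0(N)\to H^1(\cO)$ is onto, as required. If $\ip{\alpha_i}d>2g+k$, this applies to both $\beta=d$ and $\beta=d-\alpha_i^\vee$.
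\end{proof}

\subsection{Closed formula}
We now retain loop rotation. Let $\iota_\mu\in K_0^{T\times\Gm}(\Gr)$ be the class of the point $z^\mu$, and write
\[
\cO_x=\sum_\mu b_{x,\mu}\,\iota_\mu,\qquad\iota_\mu=\sum_xe_{\mu,x}\,\cO_x .
\]
Take a reduced word $t_\mu=s_{i_1}\cdots s_{i_l}$ and put $\gamma_k=s_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k}$. Proposition~1 of \cite{LLMS}, whose proof is valid for the affine torus, gives
\begin{equation}\label{E:e}
e_{\mu,x}=\sum_K\prod_{k\in K}(1-e^{\gamma_k})\prod_{k\notin K}e^{\gamma_k}.
\end{equation}
The sum is over subwords $K$ whose Demazure product lies in $xW$. In our conventions $e^{\alpha_0}=q^{-1}e^{-\theta}$, where $\theta$ is the highest root, and $t_\mu(e^\beta)=q^{\ip\beta\mu}e^\beta$.

Identify $X^T$ with the set of minimal coset representatives in $W$. Taking the product over the weights $\chi$ of $T_v$, define the rational function
\[
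E_{\mu,v}=\prod_\chi\frac{\prod_{k\geq0}(1-q^{-k}e^{-\chi})}{\prod_{k\geq\ip\chi\mu}(1-q^{-k}e^{-\chi})}.
\]
Let $\mathbf 1_v\in F\otimes_{R(T)}K_T(X)$ restrict to $1$ at $v$ and to $0$ at the other fixed points. Extend $\Psi$ linearly over $F(q)$.

\begin{thm}\label{T:formula}
Let $\xi\in\Lambda^\vee$ be regular antidominant. For $v\in X^T$, put $\mu_k=kv\xi$. Then
\begin{equation}\label{E:limit}
S^{-1}(\mathbf 1_v)=\Exp\Big(-\frac{\sum_{i\notin I_P}Q_i}{1-q}\Big)\lim_{k\to\infty}\frac{Q^{-k\xi}}{E_{\mu_k,v}}\sum_{x\in W_\af^-}e_{\mu_k,x}\,\Psi(\cO_x),
\end{equation}
where each coefficient of $Q^d$ converges in $F((q^{-1}))$. Consequently \eqref{E:fR}--\eqref{E:flip} express the classes $\Omega_g$ of $G/P$, for all $g$ and $n$, in terms of the affine coefficients \eqref{E:e}.
\end{thm}

\begin{proof}
We first show that
\begin{equation}\label{E:shift}
S(\Psi\iota_\mu)|_v=Q^{v^{-1}\mu}E_{\mu,v}\,t_\mu(J|_v).
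\end{equation}
Apply Proposition~\ref{P:hecke} on $M_1$ at the point $0$, keeping a Schubert condition $u$ at $\infty$. Restrict to the trivial bundle and expand $\cO_x$ in the classes $\iota_\mu$. We evaluate both sides by localization for $T\times\Gm$, following the standard computation of shift operators \cite{Ir}.

For the modification $z^\mu$, a fixed stable section is a constant section $v$ with trees attached at $0$ and $\infty$. The constant section has degree $v^{-1}\mu$. For each weight $\chi$ of $T_v$, its deformation complex has a summand with character $e^\chi(q^{\ip\chi\mu}-q)/(1-q)$. So it contributes $E_{\mu,v}/\lambda_{-1}(T_v^*)$. The action on the fibre over $0$ is twisted by $\mu$, so the trees there contribute $t_\mu(J|_v)$. The trees at $\infty$ contribute $S(\cO^u)|_v$ with $q$ inverted, which we denote by a bar. Thus, for $x=wt_\lambda$,
\[
\sum_v\Big(\sum_\mu b_{x,\mu}Q^{v^{-1}\mu}E_{\mu,v}\,t_\mu(J|_v)-Q^\lambda S(\cO^w)|_v\Big)\frac{\overline{S(\cO^u)|_v}}{\lambda_{-1}(T_v^*)}=0 .
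\]
This holds for all $u$, so each bracket vanishes. Inverting the matrix $(b_{x,\mu})$ gives \eqref{E:shift}.

Next we show that
\begin{equation}\label{E:Jlim}
\lim_{k\to\infty}t_{\mu_k}(J|_v)=\Exp\frac{\sum_iQ_i}{1-q}.
\end{equation}
By $W$-symmetry we may take $v=1$. The fibre over $v$ of $\ev:\Mb_{0,1}(X,d)\to X$ is smooth and proper, and it is connected by \cite{KP}. Apply localization and Kawasaki's Riemann--Roch formula on this fibre. All factors stay bounded as $k\to\infty$. The factor of a normal weight tends to $1$ if that weight is positive on $\xi$, and to $0$ if it is negative. By the Bia{\l}ynicki-Birula decomposition \cite{Op}, exactly one $\xi$-fixed component has no negative normal weight. Only this component contributes to the limit.

Write $d=\sum d_i\alpha_i^\vee$. Consider the $T$-fixed component consisting of a contracted curve with $d_i$ copies of the line $\overline{Bs_iP/P}$ attached, for each $i$; if $\sum d_i=1$, take the line alone. Smoothing a node has weight $-\alpha_i$. The normal bundle of the line is globally generated, and its weights at both fixed points are negative roots. So the weights of its sections lie on segments between negative roots. All normal weights are therefore positive on $\xi$, and this is the contributing component. Summed over $d$, its limit is the left side of \eqref{E:points} for $\A^1$ and the constant input $V=\sum_iQ_i$. For this input $f=V$, which proves \eqref{E:Jlim}.

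Finally, if $v'\neq v$, then $v'^{-1}v\xi-\xi$ is a nonzero effective class in $H_2(X)$. By \eqref{E:shift} and \eqref{E:Jlim}, the series $Q^{-k\xi}E_{\mu_k,v}^{-1}S(\Psi\iota_{\mu_k})$ therefore tends to $\Exp\big(\sum_iQ_i/(1-q)\big)\mathbf 1_v$. Applying $S^{-1}$ gives \eqref{E:limit}.
\end{proof}

\subsection{The small quantum ring}
We explain how the conjecture of \cite{LLMS} is recovered. Put $\vartheta_v(a)=R_v(a;1)/R_v(1;1)$. For $(g,n)=(0,3)$, formula \eqref{E:graph} has the form
\[
\Omega_0(a,b,c)=\sum_v\kappa_v\,\vartheta_v(a)\vartheta_v(b)\vartheta_v(c),\qquad\kappa_v\neq0 .
\]
The quantum product is defined by $\Omega_0(a\star b,c,1)=\Omega_0(a,b,c)$. Hence the $\vartheta_v$ are characters of the quantum ring, and they separate its elements.

By \eqref{E:shift}, $\vartheta_v(\Psi\iota_\mu)$ is the value at $q=1$ of the regular series $y_\mu=Q^{v^{-1}\mu}E_{\mu,v}\,t_\mu(J|_v)/J|_v$. Since $y_{\mu+\mu'}=y_\mu\,t_\mu(y_{\mu'})$, this value is multiplicative in $\mu$. The Pontryagin product satisfies $\iota_\mu\iota_{\mu'}=\iota_{\mu+\mu'}$, so $\Psi$ is a ring homomorphism.

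\section{An example: $G=SL_2$ in genus one}\label{s:example}
Let $X=\PP^1$, and let $c=e^{\pm\alpha}$ be the cotangent weight at $v$. Sums over $c$ run over both values. By \cite{GL}, $J|_v=\sum_dQ^d/\prod_{k=1}^d(1-q^k)(1-q^kc)$. Hence
\[
f_v=\frac{Q}{1-qc}-\frac{Q^2q^2c^2}{(1-qc)(1-q^2c)(1-q^2c^2)}+O(Q^3).
\]
We have $K(\Mb_{1,1})=\mathbb Z[\E]/((1-\E^4)(1-\E^6))$. The graph without edges contributes
\[
\sum_c\frac{1-c\E}{1-c}\Exp\big((1-\E^{-1})f_v(\E)\big)
\]
to $\Omega_1(1)$, and the loop contributes only from degree two on. This gives $1+\E$ in degree zero and $1-\E^{-1}$ in degree one. Theorem~\ref{T:finite} then determines all degrees:
\[
\Omega_1(1)=1+\E+\frac{Q}{1-Q}\,(1-\E^{-1}).
\]

Degree two provides an independent check. The graph without edges gives $(1-\E^{-1})\varphi(\E^2)$, where
\[
\varphi(y)=\sum_c\frac{1-c-yc}{(1-c)(1-yc)(1-yc^2)}.
\]
One finds $\varphi(y)=1$ whenever $y^2=1$ or $y^3=1$, and $\varphi'(1)=-6\tau$ with $\tau=c^3/((1-c)^2(1-c^2)^2)$. So this contribution differs from $1-\E^{-1}$ only at the double root $\E=-1$. Writing $\E=-e^t$, the difference there is $-24\tau t$ modulo $t^2$.

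The loop gives $1-\E^{-12}$ times a class of rank zero and flip trace $2\tau$. It therefore contributes $24\tau t$ at that root and nothing elsewhere. The total is $1-\E^{-1}$, in agreement with Theorem~\ref{T:finite}. In particular, the flip traces \eqref{E:flip} cannot be omitted from the formula.

\end{document}
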